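\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\ub}{\bar u}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sharp continuous dependence]{Sharp continuous dependence for the
two-dimensional Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pairs of solutions to the unforced two-dimensional Navier-Stokes
equation, with viscosity $\nu$ and $L^2$-norm at most one, which start at
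distance $\exp(-c\nu^{-2})$ and separate to a distance independent of $\nu$.
Thus the classical stability estimate of Ladyzhenskaya, Lions and Prodi is
optimal for errors of every size, up to absolute constants. For a fixed datum
the amplification of errors is $\exp(o(\nu^{-2}))$, and for a generic datum
this cannot be improved.
\end{abstract}

\maketitle

\section{Introduction}

The Navier-Stokes equation
\begin{equation}\label{nse}
u_t+(u\cdot\n)u=\nu\Delta u-\n p,\qquad \diver u=0,
\end{equation}
on $D=\R^2$ or $\T^2$ is globally well-posed in the energy space. This goes
back to Ladyzhenskaya \cite{lad} and Lions and Prodi \cite{lp}, whose argument
gives for any two solutions
\begin{equation}\label{classical}
|u(t)-v(t)|_2\leq |u_0-v_0|_2\,
\exp\Big(\frac{C}{\nu}\int_0^t|\n u|_2^2\,dt\Big)
\leq |u_0-v_0|_2\,e^{C|u_0|_2^2/\nu^2}.
\end{equation}
The ratio $|u_0|_2/\nu$ is the Reynolds number of the flow. So, to guarantee a
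forecast by \eqref{classical} one needs a number of correct digits in the datum
proportional to the \emph{square} of the Reynolds number. In this note we ask
whether such precision is really necessary.

This is a quantitative form of the predictability problem of Lorenz
\cite{lorenz}, who argued on a closure model that errors pass rapidly from small
scales to large ones. We refer to \cite{pds} for its relation to
well-posedness, and to \cite{li,fl} for upper bounds and numerics on error
growth about smooth flows. Lower bounds usually come from the instability of a
single vortex or shear layer (see for example \cite{grenier}). But an unforced
vortex of fixed shape lives for a number of turnover times proportional to the
Reynolds number, and so can produce only its first power in the exponent.
Instabilities that involve many scales are known in connection with
non-uniqueness. The self-similar scenario of Jia and \v{S}ver\'ak \cite{js} has
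numerical support in two dimensions, for data of infinite energy \cite{agkr}.
In three dimensions, cascades of errors were constructed by Coiculescu and
Palasek \cite{cp} in $BMO^{-1}$, and by Hou, Qin, Song and Zhang \cite{hqsz} in
the Leray-Hopf class. To our knowledge the optimality of \eqref{classical} has
remained open.

Let $\mathfrak m(\delta)$ be the supremum of $|u(t)-v(t)|_2$ over $t\in[0,T]$
and over all data with $|u_0|_2,|v_0|_2\leq R$ and $|u_0-v_0|_2\leq\delta$. In
Proposition~\ref{p-modulus} we prove that
\begin{equation}\label{main}
c\min\big\{R,\ \delta e^{cR^2/\nu^2}\big\}\leq\mathfrak m(\delta)\leq
\min\big\{2R,\ \delta e^{CR^2/\nu^2}\big\}
\end{equation}
for all $\nu,R,T,\delta>0$, with absolute constants $c,C>0$. This says more than
that the Lipschitz constant in \eqref{classical} is attained. An error of
relative size $e^{-cR^2/\nu^2}$ can take over a fixed fraction of the whole
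energy, however small the viscosity is. The data behind \eqref{main} depend on
$\nu$, and they have to. In Proposition~\ref{p-fixed} we show that for a fixed
$u_0$ errors are amplified at most by $\exp(o(\nu^{-2}))$, and that for generic
$u_0$ no rate can be put in place of the $o$.

Our reference flow is a sum of thin circular jets of radii $2^{-j}$, which
evolves by the heat equation. The jets die one after another, starting from the
smallest. The main point is that the leading inviscid eigenvalue of the whole
array is asymptotically the square root of a Perron-Frobenius eigenvalue. It
therefore stays separated from the rest of the spectrum, while its eigenfunction
moves from each jet to the next. About $R^2/\nu^2$ jets, each of energy
$O(\nu^2)$, supply the amplification. A short chain of stronger jets then hands
the error to a thicker and long-lived jet of energy comparable to $R^2$, where
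it becomes nonlinear.

Several ingredients are borrowed. The long-wave instability of a thin jet is
classical, see Drazin and Howard \cite{dh}. The treatment of a vortex in a
symmetric $L^2$-space, with viscosity dominated by a large amplitude, follows
Vishik \cite{vishik} and Albritton, Bru\'e and Colombo \cite{abc}. A geometric
array of diffusing swirls is used in \cite{hqsz}, where the transfer between
scales is quadratic rather than linear. Sums of frequency-localized blocks of
critical size appear in Cheskidov and Shvydkoy \cite{cs}, as does the form of
our last step, in which a quadratic quantity outgrows the energy unless the
solution leaves a given neighborhood. For Lyapunov's quadratic forms and
Perron's method see \cite{dk,henry}.

We now fix the notation. We write $|\cdot|_p$ for the $L^p$-norm and
$\ip{\cdot}{\cdot}$ for the real inner product of $L^2$. The space of divergence
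free fields in $L^2(D)$, with zero mean if $D=\T^2$, is denoted by $H$. By a
solution we mean a weak solution in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on finite
time intervals. For each datum in $H$ it exists, is unique, is continuous in
$H$, satisfies the energy equality, and belongs to all Sobolev spaces at
positive times \cite{temam}. On the plane we use polar coordinates
$(r,\theta)$ and $s=\log r$. A prime on a function denotes $\p_s=r\p_r$.

\section{Inviscid problem}

In this section and the next $D=\R^2$. A circular flow $\ub=\Om(r,t)x^\perp$
solves \eqref{nse} with viscosity $\mu$ provided $\Om_t=\mu\Delta_4\Om$, where
$\Delta_4\Om=r^{-2}(\Om''+2\Om')$ is the Laplacian of $\Om$ viewed as a radial
function on $\R^4$. If $\ub+w$ is another solution, then $\zeta=\curl w$
satisfies
\begin{equation}\label{pert}
\zeta_t=L[\Om]\zeta+\mu\Delta\zeta-w\cdot\n\zeta,\qquad
L[\Om]\zeta=-\Om\,\p_\theta\zeta-(x\cdot w)\Delta_4\Om .
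\end{equation}
We consider only odd fields, $w(-x)=-w(x)$, a symmetry preserved by the
equation. They have zero mean on circles about the origin, so Wirtinger's
inequality gives
\begin{equation}\label{hardy}
|w/r|_2\leq|\n w|_2=|\zeta|_2 .
\end{equation}

Even functions in $L^2(\R^2)$ form the orthogonal sum of the spaces $X_n$,
$n=0,2,4,\dots$, of functions $\re(g(r)e^{in\theta})$. For $n\geq2$ we regard
$X_n$ as the complex Hilbert space of profiles $g$ with $rg\in L^2(ds)$. The
operator $L[\Om]$ acts on $X_0$ as $L_0=0$, and on $X_n$ as
\[
L_n[\Om]g=-in\Om g+K_ng,\qquad K_ng=in\,r^{-2}(\Om''+2\Om')\Psi .
\]
Here $\Psi$ is the profile of the stream function. Thus $\Psi''-n^2\Psi=r^2g$,
and $e^{-s}\Psi\in L^2(ds)$ by \eqref{hardy}, which means that
\[
e^{-s}\Psi=\big((\p_s+1)^2-n^2\big)^{-1}(rg).
\]
The symbol of this multiplier is bounded by $(n^2-1)^{-1}$ and vanishes at
infinity.

Let $Y$ be the space of bounded real $C^2$ functions of $s$ such that
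$\Om',\Om''\to0$ as $s\to\pm\infty$, with the $C^2$-norm. For $\Om\in Y$ the
operator $K_n$ is compact, and
\begin{equation}\label{Kn}
\|K_n\|\leq Cn^{-1}\|\Om\|_Y .
\end{equation}
Hence the spectrum of the bounded operator $L_n[\Om]$ in $\re\lambda>0$ consists
of isolated eigenvalues of finite multiplicity. A dilation of $\Om$ preserves
$\|\Om\|_Y$ and conjugates $L_n[\Om]$ by the corresponding unitary dilation.

By a \emph{test operator} on $X_n$ we mean a self-adjoint operator $S$ of finite
rank with range in $C_c^\infty(\R^2)$. We say that $S$ is \emph{adapted} to a
pair $(\Om,\gamma)$, $\gamma>0$, if
\begin{equation}\label{adapted}
2\ip{(S-1)\zeta}{(L_n[\Om]-\gamma)\zeta}\geq\frac\gamma2|\zeta|_2^2
\quad\text{for all }\zeta\in X_n .
\end{equation}
This condition is convex in $S$, and is unchanged when the pair is multiplied by
a positive number. Note that $S=0$ is adapted if $n=0$ or
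$\|K_n\|\leq\gamma/2$.

\begin{lemma}\label{l-test}
Let $\Om\in Y$, $\gamma>0$, $n\geq 2$, and suppose that $L_n[\Om]$ has no
eigenvalue on the line $\re\lambda=\gamma$. Then some test operator $S$ is
adapted to all pairs in a neighborhood of $(\Om,\gamma)$ in $Y\times\R$. If
there is an eigenvalue to the right of this line, then
$\ip{(S-1)\Delta\psi}{\Delta\psi}>0$ for some $\psi\in C_c^\infty\cap X_n$.
\end{lemma}

\begin{proof}
Put $\mathcal L=L_n[\Om]-\gamma$. Let $P_+$ be the Riesz projection of
$\mathcal L$ for the right half-plane, which has finite rank, and let
$P_-=1-P_+$. The operators $E_\pm(t)=e^{\mp t\mathcal L}P_\pm$ decay
exponentially as $t\to+\infty$. So we may define
\[
Z=2\gamma\int_0^\infty\big(E_+^*E_+-E_-^*E_-\big)\,dt,
\]
and we have
$\mathcal L^*Z+Z\mathcal L=2\gamma(P_+^*P_++P_-^*P_-)\geq\gamma$. Modulo compact
operators $E_+=0$ and $E_-=e^{-\gamma t}e^{-in\Om t}$. Hence $Z+1$ is compact,
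and it is a norm limit of test operators. A close enough one satisfies
\eqref{adapted} with $3\gamma/4$ in place of $\gamma/2$, which gives the first
statement. Applying \eqref{adapted} to an eigenvector with $\re\lambda>\gamma$
we find that $\ip{(S-1)\zeta}{\zeta}>0$ on a nonempty open set. The functions
$\Delta\psi$ are dense in $X_n$.
\end{proof}

We now introduce the jets. Fix a nonzero real $\kappa\in C_c^\infty((1,2))$, and
let $G_\tau$ be the function on $\R^4$ with Fourier transform
$\kappa(|\xi|)e^{-\tau|\xi|^2}$. For $0<\e\leq1$ and $\tau\geq0$ we define the
radial function
\[
F_\e(x,\tau)=\e^{-7/2}\int_{\mathbb S^3}G_\tau\Big(\frac{x-y}{\e}\Big)\,dS(y),
\]
and we set $F_\e(\cdot,\infty)=0$. Then $\p_\tau F_\e=\e^2\Delta_4F_\e$, and the
Fourier transform of $F_\e$ is supported in $1<\e|\xi|<2$. Every Schwartz
seminorm of $G_\tau$ is $O(e^{-\tau})$, so for all $k,m\geq0$
\begin{equation}\label{ring}
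|\n^kF_\e(x,\tau)|\leq C_{k,m}\,\e^{-1/2-k}e^{-\tau}
\big(1+|r-1|/\e\big)^{-m}.
\end{equation}
As $\e\to0$ the sphere flattens, and
\begin{equation}\label{profile}
\e^{1/2}F_\e(\cdot,\tau)\big|_{r=1+\e y}\to
U(y,\tau)=\int_{\R^3}G_\tau(y,z)\,dz,
\end{equation}
locally uniformly in $y$ and uniformly in $\tau$. The function $U(\cdot,\tau)$
has Fourier transform $\kappa(|\xi|)e^{-\tau\xi^2}$, so it is real analytic. Its
norm $q(\tau)$ in $L^2(\R)$ is positive and satisfies
$-4q\leq dq/d\tau\leq-q$.

Given $0<\e\leq\alpha\leq1$, we call a sum
\[
\Om(x)=\sum_{l\in\Z}b_lF_{\e_l}(2^lx,\tau_l)
\]
\emph{admissible} if $\e_l\in\{\e,\alpha\}$, $\tau_l\in[0,\infty]$, and
\begin{equation}\label{adm}
0\leq b_l\leq4^{|l|},\qquad b_le^{-\tau_l}\leq2^{-|l|},\qquad b_0=1,\qquad
\tau_0\leq4 .
\end{equation}
Its \emph{amplitudes} are $a_l=b_lq(\tau_l)$. The parameters range over a compact
set in the product topology, and by \eqref{ring} both $\Om\in Y$ and
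$a\in\ell^\infty$ depend on them continuously.

For a sequence $a\geq 0$ vanishing at infinity, let $\sigma(a)^2$ be the largest
eigenvalue of the compact operator on $\ell^2(\Z)$ with matrix
\[
\mathsf A(a)=\big(3a_la_m4^{-|l-m|}\big)_{l,m\in\Z}.
\]
The matrix $\mathsf E=(3\cdot4^{-|l-m|})$ is bounded and positive, and
$\sigma(a)=\|\mathsf E^{1/2}\operatorname{diag}(a)\|$. So $\sigma$ is
homogeneous of degree one, shift invariant, and Lipschitz in the
$\ell^\infty$-norm. For admissible sums $\sigma(a)\geq\sqrt3\,q(4)$.

\begin{lemma}\label{l-gap}
There are $\alpha\in(0,1]$ and a compact interval $J\subset(0,1)$ of positive
length with the following property. For every $\e\leq\alpha$ and every
admissible sum $\Om$, the operator $L_2[\Om]$ has no eigenvalue in the strip
$\re\lambda\in\sigma(a)J$, and has an eigenvalue to the right of it.
\end{lemma}

\begin{proof}
The entries of $\mathsf A(a)$ are strictly positive on the support of $a$. By the
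Perron-Frobenius theorem the eigenvalue $\sigma(a)^2$ is simple. By compactness
of the set \eqref{adm} there is $\vartheta_0\in(0,1)$ such that all other
eigenvalues are at most $\vartheta_0^2\sigma(a)^2$. We take any
$J\subset(\vartheta_0,1)$, and put $\delta=\vartheta_0q(4)$.

Suppose that the conclusion fails for a sequence of admissible sums with
$\alpha\to0$. All limits below are taken along this sequence. We may assume that
the parameters $(b_l,\tau_l)$ converge, and from now on $b_l,\tau_l,a_l$ denote
the limiting values.

Let $|\phi|_*=\sup_s\int_s^{s+1}|\phi|$. By \eqref{ring} and \eqref{adm},
\begin{equation}\label{small}
|\Om|_*\to0,\qquad |\Om^2|_*\leq C .
\end{equation}
For a fixed $m$ consider the windows $|2^lr-1|\leq m\e_l$, $|l|\leq m$. By the
same estimates, the restriction of $\Om^2$ to the complement of their union has
$|\cdot|_*$-norm at most $C/m+o(1)$. In the $l$-th window put
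$2^lr=1+\e_ly$. There $ds=(1+o(1))\e_l\,dy$, and
$\e_l^{1/2}\Om\to b_lU(y,\tau_l)$ uniformly by \eqref{profile}. Letting
$m\to\infty$ after the limit, we draw two conclusions.

First, let $s_l=-l\log2$ and
\[
\cR_\Om f=3e^{-2|\cdot|}*(\Om^2f),\qquad
\cR f=3\sum_la_l^2f(s_l)e^{-2|\cdot-s_l|}.
\]
These operators are uniformly bounded from $C_b(\R)$ to $W^{1,\infty}(\R)$. The
windows shrink to the points $s_l$, so $\cR_\Om\to\cR$ in norm as operators from
the H\"older space $C^{1/2}(\R)$ to $C_b(\R)$. By interpolation,
\begin{equation}\label{Rconv}
\|\cR_\Om-\cR\|_{C^{1/2}\to C^{1/2}}\to0 .
\end{equation}
The operator $\cR$ is compact on $C^{1/2}$ and has the same nonzero eigenvalues
as $\mathsf A(a)$.

Second,
\begin{equation}\label{critical}
\sup_{\re\lambda\geq\delta}
\left|\frac{\Om^2}{|\lambda+2i\Om|^2}\right|_*\to0 .
\end{equation}
Since $|\lambda+2i\Om|\geq\delta$, it suffices to check this in one window and
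along a sequence of $\lambda$ for which $\e_l^{1/2}\lambda$ converges in
$\mathbb C\cup\{\infty\}$. If $b_lU(\cdot,\tau_l)$ vanishes identically, there
is nothing to prove. Otherwise it is analytic and not constant, so its level
sets are null. Then $|\lambda+2i\Om|\to\infty$ for almost every $y$, and
dominated convergence applies.

We turn to the eigenvalue problem. Let $\re\lambda\geq\delta$ and
$W=1+2i\Om/\lambda$. The equation $L_2[\Om]g=\lambda g$ is Rayleigh's equation
\begin{equation}\label{rayleigh}
\Psi''-4\Psi=\frac{W''+2W'}{W}\,\Psi,\qquad e^{-s}\Psi\in H^2(\R).
\end{equation}
The potential vanishes at $\pm\infty$. So at each end $|\Psi|+|\Psi'|$ either
decays faster than $e^{-3|s|/2}$ or grows faster than $e^{3|s|/2}$. Hence the
side condition in \eqref{rayleigh} is equivalent to boundedness of $\Psi$. In
terms of $f=\Psi/W$ and $p=W^2(f'-f)$ the equation reads
\[
f'-f=W^{-2}p,\qquad p'+p=3W^2f .
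\]
For bounded solutions this is equivalent to
\begin{gather*}
p(s)=3\int_{-\infty}^se^{y-s}(W^2f)(y)\,dy,\\
f''-4f=3(W^2-1)f+(\p_s+1)\big((W^{-2}-1)p\big).
\end{gather*}
Inverting $\p_s^2-4$, we see that $\lambda$ is an eigenvalue if and only if the
equation $f=\lambda^{-2}\cR_\Om f+\mathcal E_\lambda f$ has a nonzero solution
in $C_b$, where
\[
\mathcal E_\lambda f=-\tfrac14e^{-2|\cdot|}*
\Big(12i\lambda^{-1}\Om f+(\p_s+1)\big((W^{-2}-1)p\big)\Big).
\]
We have $|p|_\infty\leq C|f|_\infty$ by \eqref{small}. Since
$W^{-1}-1=-2i\Om/(\lambda+2i\Om)$, we also have $|W^{-2}-1|_*\to0$ by
\eqref{critical}. Thus $\|\mathcal E_\lambda\|_{C_b\to C_b}\to0$ uniformly in
$\lambda$. Taking $(1-\mathcal E_\lambda)f$ as the unknown, we conclude that
$\lambda$ is an eigenvalue exactly when
\[
\mathcal F(\lambda)=1-\lambda^{-2}\cR_\Om(1-\mathcal E_\lambda)^{-1}
\]
has a kernel in $C^{1/2}$.

The family $\mathcal F(\lambda)$ is analytic. By \eqref{Rconv} it converges in
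norm to $1-\lambda^{-2}\cR$, uniformly in $\re\lambda\geq\delta$. In particular
it is eventually Fredholm of index zero. The limit has a uniformly bounded
inverse on a slightly wider strip than $\re\lambda\in\sigma(a)J$. So eventually
there are no eigenvalues in that strip. The limit is also invertible on a small
circle about $\sigma(a)$, but not at its center. If $\mathcal F$ were invertible
in the whole disc along a subsequence, the maximum principle would bound
$\mathcal F^{-1}$ at the center uniformly, and the limit would be invertible
there. So eventually the disc contains an eigenvalue. This contradicts the
choice of the sequence.
\end{proof}

\section{Viscous cascade}

We fix $\alpha$ and $J$ from Lemma~\ref{l-gap}, and put
$\gamma_0=\sqrt3\,q(4)\min J$ and $\Om_*=F_\alpha(\cdot,0)$. The operators
$L_n[\Om_*]$ have countably many unstable eigenvalues. So we can choose
$\vartheta\in J$ such that none of them has real part
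$\gamma_*=\sqrt3\,\vartheta q(0)$. By Lemma~\ref{l-test} and \eqref{Kn} there
are test operators $S_n$ on $X_n$, $n\neq2$, all but finitely many of them zero,
which are adapted to every pair in some neighborhood $\mathcal O$ of
$(\Om_*,\gamma_*)$.

For $0<\e\leq\alpha$ and $1\leq A\leq B$ we set
\begin{gather*}
\mu=\e^2,\qquad N=\lceil B^2\rceil,\qquad h_j=\max\{A4^j,B3^j\},\\
t_0=4^{-N},\qquad t_1=\e^{-1},\qquad t_2=\e^{-7/4}.
\end{gather*}
Note that $h_0=B$ and $3\leq h_{j+1}/h_j\leq4$. We define $\ub=\Om x^\perp$ by
\begin{equation}\label{base}
\Om(x,t)=BF_\alpha(x,\tau_0)+\sum_{j\geq1}h_jF_\e(2^jx,\tau_j),
\end{equation}
where $\tau_0=\e^2t/\alpha^2$ and $\tau_j=4^jt$ for $j\geq1$. For $t>0$ this is
a Schwartz solution of \eqref{nse} with viscosity $\mu$. We also put
\[
\gamma(t)=\vartheta\,\sigma\big((h_jq(\tau_j))_{j\geq0}\big),
\]
the sequence being extended by zero. By \eqref{ring}, with a constant $C_0\geq1$
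independent of $\e,A,B$,
\begin{equation}\label{lip}
|\n\ub(t)|_\infty\leq
C_0\Big(\alpha^{-3/2}B+\e^{-3/2}\sum_{j\geq1}h_je^{-4^jt}\Big).
\end{equation}

On $[t_1,t_2]$ we have $\tau_0\leq\e^{1/4}/\alpha^2$, while the sum over
$j\geq1$ in \eqref{base} has $Y$-norm at most $CB\e^{-5/2}e^{-1/\e}$. Hence
$B^{-1}(\Om(t),\gamma(t))\to(\Om_*,\gamma_*)$ as $\e\to0$, uniformly in
$t\in[t_1,t_2]$, $A$ and $B$. We fix $\e$ so small that $\tau_0\leq4$ for
$t\leq t_2$, and
\begin{gather}
B^{-1}(\Om(t),\gamma(t))\in\mathcal O\quad\text{for }t\in[t_1,t_2],
\label{frozen}\\
\alpha^{-3/2}(t_1+1)\leq\e^{-3/2},\qquad
\gamma_0(t_2-t_1-1)\geq25C_0\e^{-3/2}.\label{long}
\end{gather}
From now on constants may depend on $\e$, and also on $A$ once it has been
chosen. They never depend on $B$.

\begin{lemma}\label{l-linear}
One can choose $A$ so that the following holds for all $B\geq A$. There are a
Lipschitz family of test operators $S(t)$ on $X_2$, $t_0\leq t\leq t_2$, adapted
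to $(\Om(t),\gamma(t))$, and a solution $z$ of \eqref{nse} linearized about
$\ub$, with vorticity $\xi\in X_2$, such that
\begin{gather}
\ip{(S(t)-1)\xi(t)}{\xi(t)}\geq1\quad\text{for }t\in[t_1,t_2],\label{cone}\\
|z(4^{-k})|_2\leq CB^{1/2}2^{-k}\quad\text{for }0\leq k\leq N.\label{decay}
\end{gather}
For $t\geq t_1$ we have $\|S\|+\|\p_tS\|\leq C$, and the range of $S$ lies in a
finite-dimensional subspace of $C_c^\infty$ independent of $B$.
\end{lemma}

\begin{proof}
Let $I_0=[1,t_2]$ and $I_k=[4^{-k},4^{1-k}]$ for $1\leq k\leq N$. For $t\in I_k$
the function $h_k^{-1}\Om(2^{-k}x,t)$ is an admissible sum. Indeed, its
coefficients $b_l=h_{k+l}/h_k$ are at most $3^l$ for $l<0$, while for $l>0$ we
have $b_l\leq4^l$ and $\tau_{k+l}\geq4^l$. Consequently, on $I_k$,
\begin{equation}\label{slow}
\begin{gathered}
\gamma(t)\geq\gamma_0h_k\geq\gamma_0A4^k,\\
\|t\p_t\Om\|_Y+|t\p_t\gamma|\leq C\sum_jh_j\tau_je^{-\tau_j}\leq Ch_k .
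\end{gathered}
\end{equation}

The pairs $(\Om,\vartheta\sigma(a))$ that come from admissible sums form a
compact subset of $Y\times\R$. By Lemmas~\ref{l-test} and \ref{l-gap} there are
$\delta_1>0$ and a finite list of test operators such that, for each of these
pairs, one operator of the list is adapted to the whole $\delta_1$-ball about
it. With each operator of the list we fix a function $\psi$ as in
Lemma~\ref{l-test}. None of this depends on $A$ or $B$.

We mark the times $t_0e^{m\delta_2}\leq t_2$, $m=0,1,\dots$. To a marked time in
$I_k$ we assign the corresponding operator of the list, dilated to the scale
$2^{-k}$. If $\delta_2$ is small enough, then by \eqref{slow} this operator is
adapted to $(\Om(t),\gamma(t))$ as long as $\log t$ differs from its marked
value by at most $\delta_2$. We define $S(t)$ by linear interpolation, and keep
it constant after the last marked time. By convexity $S(t)$ is adapted for all
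$t$, and
\[
\|S\|\leq C,\qquad \|\p_tS\|+\|\Delta S\|\leq C4^k\quad\text{on }I_k,
\]
with $C$ independent of $A$. The last statement of the lemma is now clear.

Let $z(t_0)=\n^\perp(\psi(2^N\cdot))$, where $\psi$ belongs to the operator used
at $t_0$. Then $Q=\ip{(S-1)\xi}{\xi}$ satisfies $Q(t_0)>0$ and
$|z(t_0)|_2^2\leq CQ(t_0)$. We have $\xi_t=L_2[\Om]\xi+\mu\Delta\xi$ and
$\ip{\xi}{\Delta\xi}\leq0$. So \eqref{adapted} gives
\begin{equation}\label{Qdot}
\frac{dQ}{dt}\geq2\gamma Q+
\Big(\frac\gamma2-\|\p_tS\|-2\mu\|\Delta S\|\Big)|\xi|_2^2 .
\end{equation}
By \eqref{slow} we can fix $A\geq1/\gamma_0$ so large that the bracket is at
least $1$. Then $Q$ increases, it gains a factor of at least $e^6$ on each
$I_k$, $k\geq1$, and $\int_{t_0}^t|\xi|_2^2\leq Q(t)$. We multiply $z$ by a
constant so that $Q(t_1)=1$. This gives \eqref{cone} and $Q(4^{-k})\leq4^{-k}$.

Finally, by \eqref{ring},
\[
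r^2|\n\ub|\leq C\sum_{j\geq 0}h_j4^{-j}\frac{(2^jr)^2}{(1+2^jr)^{4}}\leq CB.
\]
The energy inequality for $z$ and \eqref{hardy} imply
\[
|z(t)|_2^2\leq|z(t_0)|_2^2+CB\int_{t_0}^t|\xi|_2^2\leq CB\,Q(t),
\]
and \eqref{decay} follows.
\end{proof}

We cannot simply start the nonlinear equation from a small multiple of $z$,
because the higher harmonics it generates may grow much faster than $z$. We
correct the datum by Perron's method. Let
\[
\Lambda=5C_0\e^{-3/2}B,\qquad \eta=B^{-2}e^{-4\Lambda}.
\]

\begin{lemma}\label{l-nonlinear}
There is $\rho>1$ such that for all large $B$ equation \eqref{nse} with
viscosity $\mu$ has an odd solution $\ub+w$ on $[t_0,\infty)$ with
$|w(t_0)|_2\leq\rho^{-N}$ and
\begin{equation}\label{shadow}
\begin{aligned}
\int_{t_1}^{t_1+1}|\n z|_2^2\,dt&\leq CBe^{2\Lambda},\\
\int_{t_1}^{t_1+1}|\n(w-\eta z)|_2^2\,dt&\leq C\eta^4B^2e^{6\Lambda}.
\end{aligned}
\end{equation}
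\end{lemma}

\begin{proof}
Let $j_0=O(\log B)$ be the least $j\geq1$ with $h_j=A4^j$. For $k\geq j_0$ and
$1\leq t\leq4$ we compare $\ub_k=2^{-k}\ub(2^{-k}x,4^{-k}t)$ with the field
\[
\ub_\infty=A\sum_{l\in\Z}4^lF_\e(2^lx,4^lt)\,x^\perp,
\]
which does not depend on $B$. The $l$-th term of this series is bounded by
$C2^le^{-4^l}$, so $\ub_\infty$ is bounded and vanishes at spatial infinity. The
jets with $j\geq j_0$ give exactly the terms with $l\geq j_0-k$, and a jet with
$j<j_0$ contributes at most $C2^{-k-j}h_j$ to $|\ub_k|_\infty$. Hence
\begin{equation}\label{close}
|\ub_k-\ub_\infty|_\infty\leq C2^{j_0-k}.
\end{equation}

Put $w_k=2^{-k}w(2^{-k}\cdot,4^{-k})$, and define $z_k$ in the same way. This
rescaling preserves the $L^2$-norm. On the space of odd fields in $H$ the
evolution over $I_k$ takes the form
\[
z_{k-1}=M_kz_k,\qquad w_{k-1}=M_kw_k+\mathcal N_k(w_k),
\]
where $M_k$ is the linearized evolution about $\ub_k$ from $t=1$ to $t=4$,
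followed by a fixed unitary dilation. The fields $\ub_k$ are uniformly bounded.
So the linearized equation with a force $\diver f$, $f\in L^2_{t,x}$, is
solvable in the energy class with uniform bounds. The energy class embeds in
$L^4_{t,x}$ by Ladyzhenskaya's inequality. Picard iteration then shows that
$\mathcal N_k(0)=0$ and
\begin{equation}\label{quad}
|\mathcal N_k(v)-\mathcal N_k(\tilde v)|_2\leq
C(|v|_2+|\tilde v|_2)|v-\tilde v|_2
\end{equation}
on a small ball, uniformly in $k\geq j_0$.

Let $M$ be defined like $M_k$, with $\ub_\infty$ in place of $\ub_k$. By
\eqref{close}, $\|M_k-M\|\leq C2^{j_0-k}$. If $\mathbb P$ is the Leray
projection, the operators
\[
v\mapsto e^{t\mu\Delta}\mathbb P\diver(\ub_\infty\otimes v+v\otimes\ub_\infty)
\]
are compact on $L^2$ and have norm $O(t^{-1/2})$. So by Duhamel's formula $M$ is
the sum of a contraction and a compact operator. Its spectrum outside the unit
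disc is discrete, and we fix $\rho\in(1,2)$ such that the circle
$|\lambda|=\rho$ does not meet it. Let $P$ be the Riesz projection for
$|\lambda|>\rho$.

Let $k_1>j_0$, and consider the problem
\begin{equation}\label{perron}
y_{k-1}=M_ky_k+f_k,\qquad k_1<k\leq N,
\end{equation}
in the norm $\|y\|=\max_k\rho^k|y_k|_2$. If all $M_k$ are replaced by $M$, a
solution is given by
\[
y_k=\sum_{l>k}M^{l-k-1}(1-P)f_l-\sum_{l\leq k}M^{l-k-1}Pf_l,
\]
and $\|y\|\leq C\|f\|$ independently of $k_1$ and $N$. We take $k_1-j_0$ to be a
large constant. A Neumann series then yields a linear solution operator for
\eqref{perron} with a bound of the same kind.

We look for $w_k=\eta z_k+y_k$, which amounts to \eqref{perron} with
$f_k=\mathcal N_k(\eta z_k+y_k)$. By \eqref{decay}, the sequence $\eta z_k$ has
norm at most $C\eta B^{1/2}$, which is small for large $B$. By \eqref{quad} and
the contraction principle there is a solution with $\|y\|\leq C\eta^2B$. Its
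term $w_N$ is our initial perturbation, and
$|w(t_0)|_2\leq C\eta B^{1/2}\rho^{-N}\leq\rho^{-N}$.

It remains to cross the interval $I=[4^{-k_1},t_1+1]$. By \eqref{lip},
\eqref{long}, and $k_1=O(\log B)$, we have for large $B$
\[
\int_I|\n\ub|_\infty\,dt\leq C_0\e^{-3/2}\big(B+3B+A(k_1+1)\big)\leq\Lambda .
\]
Let $\|v\|_I=\sup_I|v|_2+(\int_I|\n v|_2^2)^{1/2}$. The energy estimate gives
$\|z\|_I\leq CB^{1/2}e^\Lambda$ and $\|w\|_I\leq C\eta B^{1/2}e^\Lambda$. The
difference $w-\eta z$ solves the linearized equation with the force
$-\diver(w\otimes w)$. Therefore
\[
\|w-\eta z\|_I\leq Ce^\Lambda\big(\eta^2B+\|w\|_I^2\big)
\leq C\eta^2Be^{3\Lambda}. \qedhere
\]
\end{proof}

\begin{proposition}\label{p-cascade}
There is $d>0$ such that for all large $B$ the solutions $\ub$ and $\ub+w$
satisfy
\[
|\ub(t_0)|_2\leq CB,\qquad |w(t_0)|_2\leq\rho^{-B^2},\qquad
\max_{t_1\leq t\leq t_2}|w(t)|_2>dB .
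\]
\end{proposition}

\begin{proof}
The norm of $\ub$ in $L^2(\R^2)$ is a constant multiple of the norm of $\Om$ in
$L^2(\R^4)$. The terms of \eqref{base} with $j\geq1$ have disjoint Fourier
supports. Hence
\[
|\ub(t_0)|_2^2\leq CB^2+C\sum_{j\geq1}\big(h_j4^{-j}e^{-4^{j-N}}\big)^2
\leq C(B^2+N)\leq CB^2 .
\]
The second inequality is contained in Lemma~\ref{l-nonlinear}.

For $t\in[t_1,t_2]$ let $\mathcal S(t)$ act as $S(t)$ on $X_2$ and as $S_n$ on
the other spaces $X_n$. By Lemma~\ref{l-linear} and \eqref{frozen} each of its
blocks is adapted to $(\Om(t),\gamma(t))$. Moreover $\mathcal S$ and
$\p_t\mathcal S$ are bounded, and the range of $\mathcal S$ lies in a fixed
finite-dimensional subspace of $C_c^\infty$. Let $\zeta=\curl w$ and
\[
\mathcal Q(t)=\ip{(\mathcal S-1)\zeta}{\zeta}.
\]
Moving the curl onto the functions in the range of $\mathcal S$ we obtain
\begin{equation}\label{upper}
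\mathcal Q\leq\ip{\mathcal S\zeta}{\zeta}\leq C|w|_2^2 .
\end{equation}
On the other hand, by \eqref{cone}, \eqref{shadow} and the choice of $\eta$,
\[
\int_{t_1}^{t_1+1}\mathcal Q\,dt\geq
\eta^2-C\eta^3B^{3/2}e^{4\Lambda}-C\eta^4B^2e^{6\Lambda}\geq\eta^2/2 .
\]
So $\mathcal Q(t_*)\geq\eta^2/2$ at some $t_*\in[t_1,t_1+1]$.

We differentiate $\mathcal Q$ using \eqref{pert}. The linear terms are treated
block by block, as in \eqref{Qdot}. Since $\ip{\zeta}{w\cdot\n\zeta}=0$, the
nonlinear term contributes
\[
2\ip{w\cdot\n\mathcal S\zeta}{\zeta}\geq
-2|w|_2|\n\mathcal S\zeta|_\infty|\zeta|_2\geq-C|w|_2|\zeta|_2^2 .
\]
Thus
\[
\frac{d\mathcal Q}{dt}\geq2\gamma\mathcal Q+
\Big(\frac\gamma2-C-C|w|_2\Big)|\zeta|_2^2,\qquad\gamma\geq\gamma_0B .
\]
Let $d=\gamma_0/(4C)$, and suppose that $|w|_2\leq dB$ on $[t_1,t_2]$. For large
$B$ the bracket is nonnegative, and by \eqref{long}
\[
\mathcal Q(t_2)\geq\tfrac12\eta^2e^{2\gamma_0B(t_2-t_1-1)}
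\geq\tfrac12\eta^2e^{10\Lambda}=\tfrac12B^{-4}e^{2\Lambda}.
\]
Since $\Lambda\geq B$, this contradicts \eqref{upper} for large $B$.
\end{proof}

\section{Continuous dependence for NSE}

We return to an arbitrary viscosity, and to $D=\R^2$ or $\T^2$. The $L^2$-norm
is invariant under the scaling of the equation. So the pair of solutions just
constructed can be concentrated at a point and added to any flow.

\begin{lemma}\label{l-local}
There are absolute constants $c,C>0$ with the following property. Let $f\in H$,
$T>0$ and $R\geq C\nu$. Then there are data $u_0,v_0\in H$ within distance $R$
of $f$ such that
\[
|u_0-v_0|_2\leq Re^{-cR^2/\nu^2},\qquad
\sup_{0\leq t\leq T}|u(t)-v(t)|_2\geq cR .
\]
\end{lemma}

\begin{proof}
The map $u\mapsto(\nu/\mu)u(x,t_0+\nu t/\mu)$ turns solutions with viscosity
$\mu$ into solutions with viscosity $\nu$. We apply it to $\ub$ and $\ub+w$,
with $B$ a small constant multiple of $R/\nu$. By Proposition~\ref{p-cascade} we
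get solutions $\tilde u,\tilde v$ on $\R^2$ and a time $t_*$ with
\begin{gather*}
|\tilde u_0|_2,\ |\tilde v_0|_2<R,\qquad
|\tilde u_0-\tilde v_0|_2<Re^{-cR^2/\nu^2},\\
|\tilde u(t_*)-\tilde v(t_*)|_2>cR .
\end{gather*}
By density and \eqref{classical} we may assume that the data belong to
$C_c^\infty$.

For large $\lambda$ let $u$ be the solution on $D$ with datum
$f+\lambda\tilde u_0(\lambda x)$, and define $v$ likewise. These data satisfy
the required bounds. The fields $u^\lambda=\lambda^{-1}u(x/\lambda,t/\lambda^2)$
solve \eqref{nse} on $\lambda D$, and their data converge to $\tilde u_0$ in
$L^2_{loc}(\R^2)$. They are uniformly bounded in the energy class, hence in
$L^4_{t,x}$, and their pressures are bounded in $L^2_{t,x}$. By the Aubin-Lions
lemma a subsequence converges strongly in $L^2_{loc}$ in space-time, and weakly
in $L^2_{loc}(\R^2)$ at every time. The limit is a solution on $\R^2$ with datum
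$\tilde u_0$, so it is $\tilde u$. The same holds for $v$. By lower
semicontinuity of the norm, $|(u-v)(t_*/\lambda^2)|_2>cR$ for arbitrarily large
$\lambda$, and we can have $t_*/\lambda^2\leq T$.
\end{proof}

\begin{proposition}\label{p-modulus}
There are absolute constants $c,C>0$ such that for all $\nu,R,T,\delta>0$
\[
c\min\big\{R,\ \delta e^{cR^2/\nu^2}\big\}\leq\mathfrak m(\delta)\leq
\min\big\{2R,\ \delta e^{CR^2/\nu^2}\big\}.
\]
\end{proposition}

\begin{proof}
The upper bound follows from \eqref{classical} and the energy equality. If
$R/\nu$ is below the threshold of Lemma~\ref{l-local}, the lower bound follows
from $\mathfrak m(\delta)\geq\min\{R,\delta\}$, which is seen at $t=0$.
Otherwise the lemma with $f=0$ gives $\mathfrak m(\delta)\geq cR$ for
$\delta\geq\delta_*=Re^{-cR^2/\nu^2}$. If $\delta<\delta_*$, we divide the
segment from $u_0$ to $v_0$ into $\lceil\delta_*/\delta\rceil$ equal parts. It
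lies in the ball of radius $R$, so the triangle inequality yields
$cR\leq2(\delta_*/\delta)\,\mathfrak m(\delta)$.
\end{proof}

We finally keep the datum fixed and let the viscosity vanish.

\begin{proposition}\label{p-fixed}
Let $0<T<\infty$.
\begin{enumerate}
\item For every $u_0\in H$ we have, uniformly in $v_0\in H$,
\[
\sup_{0\leq t\leq T}|u(t)-v(t)|_2\leq|u_0-v_0|_2\,\exp\big(o(\nu^{-2})\big)
\quad\text{as }\nu\to0 .
\]
\item Let $\phi(\nu)>0$ tend to zero as $\nu\to0$, however slowly. For every
$u_0$ in a dense $G_\delta$ subset of $H$ there are a sequence $\nu\to0$ and
data $v_0=v_0^\nu$ such that
\begin{equation}\label{generic}
|u_0-v_0|_2<e^{-\phi(\nu)/\nu^2},\qquad
\sup_{0\leq t\leq T}|u(t)-v(t)|_2>\phi(\nu).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On the interval $[0,\nu]$ the exponent in the first inequality of
\eqref{classical} is at most $C\nu^{-2}(|u_0|_2^2-|u(\nu)|_2^2)$. The weak form
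of the equation and the energy bound show that $u(\nu)\rightharpoonup u_0$ as
$\nu\to0$. So $|u(\nu)|_2\to|u_0|_2$, and this exponent is $o(\nu^{-2})$.

For later times let $w=u-v$ and $\omega=\curl u$. We have
\[
\tfrac12\tfrac{d}{dt}|w|_2^2+\nu|\n w|_2^2\leq|\n u|_4|w|_{8/3}^2
\leq C|\n u|_4|w|_2^{3/2}|\n w|_2^{1/2},
\]
and hence $\frac{d}{dt}|w|_2^2\leq C\nu^{-1/3}|\n u|_4^{4/3}|w|_2^2$. The
enstrophy and energy balances give
\[
2\nu\int_t^\infty|\n\omega|_2^2\leq|\omega(t)|_2^2\leq\frac{|u_0|_2^2}{2\nu t}.
\]
Since $|\n u|_4^4\leq C|\omega|_2^2|\n\omega|_2^2$, we obtain
$\int_t^{2t}|\n u|_4^4\leq C\nu^{-3}t^{-2}$, and by H\"older's inequality
$\int_t^{2t}|\n u|_4^{4/3}\leq C\nu^{-1}$, with $C$ depending on $|u_0|_2$. So
the interval $[\nu,T]$ adds at most $C\nu^{-4/3}\log(2T/\nu)$ to the exponent.

(2) Let $O_n$ be the set of $u_0\in H$ for which \eqref{generic} holds with some
$\nu<1/n$ and some $v_0$. It is open by \eqref{classical}. Given $f\in H$ and
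$0<R<1$, we apply Lemma~\ref{l-local} with $\nu<1/n$ so small that $R\geq C\nu$
and $\phi(\nu)<cR^2$. This produces a point of $O_n$ within distance $R$ of $f$.
Thus every $O_n$ is dense, and Baire's theorem finishes the proof.
\end{proof}

\end{document}
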